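\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}

\title{Palindromic continued fractions\\ over fields of finite transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Long symmetric patterns cannot occur early and often in the continued fraction of an algebraic number of degree at least three. Adamczewski and Bugeaud \cite{AB} proved that a number whose partial quotients begin with arbitrarily long palindromes is quadratic or transcendental. They also treated prefixes $WUV\overline U$, where $\overline U$ is the reversal of $U$, when $W$ is short and the denominators of the convergents grow at most exponentially. Bugeaud \cite[Theorem 5.1]{Bu} showed, under the same growth assumption, that it suffices for $|V|/|U|$ and $|W|/|U|$ to be bounded. Quantitative forms of the method give transcendence measures \cite{AB2} and, for repetitions, lower bounds for the block complexity \cite{St}. All these results compare a number with the field of algebraic numbers, because the Subspace Theorem requires algebraic coefficients.

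Much less is known about algebraic independence. The published results known to us rest either on approximations of Liouville type \cite{Ad,Bun} or on a functional equation, as in Mahler's method \cite{Ni,NTT}. A general palindromic continued fraction offers neither: its partial quotients may be bounded, and a positive proportion of them may be chosen freely.

In this paper the field of algebraic numbers is replaced by an arbitrary real field of finite transcendence degree. We show that $k$ quasi-palindromic continued fractions generate a field of transcendence degree at least proportional to $k$, provided that their symmetries are frequent, non-degenerate and have independent denominators. The criteria of \cite{AB} and the quasi-palindromic criterion of \cite{Bu} are the extreme case in which one only asserts that this degree is positive.

The main statements are in Section 2. Section 3 gives examples with bounded partial quotients, and shows that the order of our bound is optimal. In Section 4 we show that full algebraic independence can fail. Section 5 collects the lemmas, and Sections 6 and 7 contain the remaining proofs.

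\section{Main results}

Words are written on the alphabet of positive integers. We denote by $|U|$ the length of $U$ and by $K(U)$ the denominator of $[0;U]$, with $K(U)=1$ if $U$ is empty. A \emph{prefix} of the irrational number $\alpha=[0;a_1,a_2,\ldots]$ is a word $a_1\ldots a_\ell$. This word has \emph{period} $p$ if $a_{i+p}=a_i$ for $1\le i\le\ell-p$.

We call $\theta>1$ a \emph{palindromic ratio} of $\alpha$ if $\alpha$ has palindromic prefixes $Z_1,Z_2,\ldots$ of increasing lengths such that
\begin{gather}
\lim_{n\to\infty}\frac{\log K(Z_{n+1})}{\log K(Z_n)}=\theta,\label{ratio}\\
|Z_{n+1}|-|Z_n|\ \text{is not a period of}\ Z_{n+2}\ \text{for large }n.\label{nonper}
\end{gather}
The second condition excludes periodic words. It follows from the first if $(Z_n)$ lists all the palindromic prefixes of $\alpha$ (Lemma \ref{pal}). Two ratios are \emph{multiplicatively independent} if the quotient of their logarithms is irrational.

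\begin{theorem}\label{T1}
Let $\mathbb L\subset\R$ be a field of finite transcendence degree $t$ over $\Q$, and let $\Theta>1$. Only finitely many $\theta\le\Theta$ are palindromic ratios of elements of $\mathbb L$. If $k$ of them are pairwise multiplicatively independent, then
\[
k\le 8000\,t\,\Theta^4\log(21\Theta).
\]
\end{theorem}

Nothing is assumed on the size of the partial quotients. We may replace $\mathbb L$ by its algebraic closure in $\R$. Thus, for all $\theta$ outside a discrete set depending on $\mathbb L$, \emph{every} number with palindromic ratio $\theta$ is transcendental over $\mathbb L$. For $t=0$ the exceptional set is empty.

Theorem \ref{T1} is deduced from a criterion which needs neither exact palindromes nor a limit such as \eqref{ratio}. A \emph{reflection} of $\alpha$ is a triple of words $(W,U,Z)$, with $U$ non-empty, such that $Z$ is a prefix of $\alpha$ which begins with $WU$ and ends with $\overline U$. Its \emph{denominator} is $Q=K(Z\overline W)$. A prefix $Z=WUV\overline U$ gives a reflection. Since overlaps are allowed, so does a palindromic prefix $Z$, with $W$ empty and $U=Z$.

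To measure how far $[0;U]=p/q$, in lowest terms, is from a simple quadratic number, put
\[
\kappa(U)=\min_{(a,b,c)\in\Z^3\setminus\{0\}}\max\bigl\{|a|,\,|b|,\,|c|,\,|ap^2+bpq+cq^2|\bigr\}.
\]
Almost all words satisfy $\kappa(U)>K(U)^{1/5}$. Indeed, by counting the possible $a,b,c,q$ and values of the form, one sees that only $O(N^{9/5})$ fractions with $q\le N$ have $\kappa\le N^{1/5}$.

Let $\alpha_1,\ldots,\alpha_k$ be irrational numbers in $(0,1)$, not necessarily distinct, and let $\eps\ge0$, $C\ge1$, $\rho\ge0$. Given $\delta>0$ and $F\in\Z[T_1,\ldots,T_k]$, let $\mathcal G_F$ be the set of real $u\ge0$ for which each $\alpha_j$ has a reflection $(W_j,U_j,Z_j)$, with denominator $Q_j$, such that
\begin{itemize}
\item[(i)] $e^u\le\log Q_j\le Ce^u$ for every $j$;
\item[(ii)] $K(U_j)\ge Q_j^{\delta}$ and $\kappa(U_j)\ge Q_j^{\eps}$ for every $j$;
\item[(iii)] $F(Q_1,\ldots,Q_k)\ne0$.
\end{itemize}
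This set is a countable union of intervals. We say that \emph{Condition $(*)_{\eps,C,\rho}$} holds if, for some $\delta>0$ and every $F\ne0$, the set $\mathcal G_F$ is unbounded and has upper density at least $\rho$.

\begin{theorem}\label{T2}
If $\alpha_1,\ldots,\alpha_k$ are not quadratic and satisfy Condition $(*)_{\eps,C,\rho}$, then
\[
\operatorname{tr.deg}_{\Q}\Q(\alpha_1,\ldots,\alpha_k)>\frac{\rho\,\eps^2\,k}{8000\log(21C)}.
\]
\end{theorem}

The case $k=C=1$, $\eps=\rho=0$ reads as follows.

\begin{corollary}\label{C1}
If $\alpha$ has a sequence of reflections with $Q\to\infty$ and $\log Q=O(\log K(U))$, then $\alpha$ is quadratic or transcendental.
\end{corollary}

Since $K(U)\ge2^{(|U|-1)/2}$, this contains the three criteria of \cite{AB} and Theorem 5.1 of \cite{Bu}. It also applies, with no growth assumption, whenever infinitely many prefixes of $\alpha$ are products of a bounded number of palindromes: take for $U$ the factor for which $K(U)$ is largest. The proof of this extreme case is Bugeaud's argument, with lengths replaced by continuants. We do not know whether his growth assumption can be dropped when the hypothesis is stated in terms of lengths.

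The new part of Theorem \ref{T2} is the case $\rho\eps>0$, whose proof does not use the Subspace Theorem. It goes beyond transcendence only when $k$ is large, and it does not tell which of the $\alpha_j$ are independent.

\section{Examples with bounded partial quotients}

Let $\theta>2$. Let $V_1,V_2,\ldots$ be any palindromes on $\{1,2\}$, of strictly increasing lengths, such that $\log K(V_{n+1})/\log K(V_n)\to\theta$. For instance, $V_n$ may consist of $\lfloor\theta^n\rfloor$ letters $1$. Put $Z_1=3$ and $Z_{n+1}=Z_nV_nZ_n$, and let
\[
\xi_\theta=[0;3,V_1,3,V_2,3,V_1,3,V_3,\ldots]
\]
be the number having all the $Z_n$ as prefixes.

By Lemma \ref{basic}, $\log K(Z_{n+1})=2\log K(Z_n)+\log K(V_n)+O(1)$. Hence $\log K(Z_n)/\log K(V_n)$ tends to $1/(\theta-2)$, and \eqref{ratio} holds. The factor $3V_{n+1}3$ occurs only once in $Z_{n+2}$, at position $|Z_{n+1}|$, and this gives \eqref{nonper}. So $\theta$ is a palindromic ratio of $\xi_\theta$.

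\begin{corollary}
Choose the words $V_n$ arbitrarily for each $\theta$. Every infinite bounded subset of $(2,\infty)$ has an infinite subset on which the numbers $\xi_\theta$ are algebraically independent. Among any $k$ of the numbers $\xi_{3+1/j}$, $j\ge1$, at least $10^{-7}k$ are algebraically independent.
\end{corollary}

Both assertions follow from Theorem \ref{T1}, the second with $\Theta=4$. Indeed, two multiplicatively dependent rationals greater than $1$ are powers of a single rational, so the larger cannot have the smaller denominator. The numbers $3+1/j$ are therefore pairwise multiplicatively independent.

The same examples show that, for $\eps=1/9$ and $\rho=1$, the order $k/\log C$ in Theorem \ref{T2} cannot be improved. We make no such claim for the powers of $\eps$ and $\Theta$.

\begin{theorem}\label{T3}
For all positive integers $r$ and $l$, there is a family of $k=rl$ non-quadratic numbers which satisfies Condition $(*)_{1/9,\,3^l,\,1}$ and generates a field of transcendence degree at most $r$.
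\end{theorem}

The proof is at the end of Section 7.

\section{Dependent numbers with independent palindromic ratios}

One might hope that numbers with pairwise multiplicatively independent ratios are always algebraically independent. This is false. In fact, no bound for $k$ in Theorem \ref{T1} can depend on $t$ alone.

\begin{theorem}\label{T4}
For every $k\ge3$ there are real numbers $\xi$ and $\eta>0$ such that the numbers $\alpha_j=\xi+j\eta$, $1\le j\le k$, lie in $(0,1)$ and have pairwise multiplicatively independent palindromic ratios.
\end{theorem}

\begin{proof}
Let $h$ be large and let $I\subset(0,1)$ be an interval of length at least $e^{-h/10}$. We first show that $I$ contains an interval of length $e^{-3h}$ whose points all begin with the same palindrome $Z=Ya\overline Y$, where $\log K(Z)=h+O(1)$ and the letter $a$ exceeds $e^{h/2}$.

Put $N=\lceil3e^{h/10}\rceil$. The middle third of $I$ contains a fraction $[0;Y']$ with $K(Y')\le N$. Let $Y$ be $Y'$ followed by the letter $N$. The numbers beginning with $Y$ lie in $I$, and $K(Y)\le2N^2$. Take $a=\lceil e^hK(Y)^{-2}\rceil$. Lemma \ref{basic} gives $e^h\le K(Z)\le8e^h$, and the numbers beginning with $Z$ fill an interval of length at least $K(Z)^{-2}/2$. This proves the claim.

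We now choose the scales so that no three are close. Put $\beta_j=j+\sqrt2$ and $v_{j,n}=(n+j^2\sqrt2)/\beta_j$. Let $i,j,l$ be distinct. The combination of $\beta_i,\beta_j,\beta_l$ with coefficients $j-l,\,l-i,\,i-j$ vanishes. The same combination of $\beta_iv_{i,n},\,\beta_jv_{j,n'},\,\beta_lv_{l,n''}$ lies in a fixed non-zero class modulo $1$. Hence there is $\gamma>0$ such that a closed interval of length $\gamma$ contains $v_{j,n}$ for at most two pairs $(j,n)$, and never for two with the same $j$. Put
\[
h_{j,n}=10^{4v_{j,n}/\gamma},\qquad \theta_j=h_{j,n+1}/h_{j,n}=10^{4/(\gamma\beta_j)}>10^4.
\]
The $\theta_j$ are pairwise multiplicatively independent. List the $h_{j,n}$ in non-decreasing order, and cut the list wherever the quotient of two neighbours exceeds $100$. Each group has one term, or two terms with different indices $j$.

Start from a closed disc of the $(\xi,\eta)$-plane on which $\eta>0$ and $0<\alpha_j<1$ for all $j$, and discard finitely many groups. Suppose that we reach a group $h=h_{i,n}\le h'=h_{j,n'}$ with a disc of radius at least $e^{-h/20}$. Its image under the linear isomorphism $(\xi,\eta)\mapsto(\alpha_i,\alpha_j)$ contains a square of side $e^{-h/10}$. By the claim, there is a closed subdisc of radius $e^{-5h'}$ on which $\alpha_i$ and $\alpha_j$ begin with palindromes as above, with parameters $h$ and $h'$. A group with one term is treated likewise, with $h'=h$. The next group starts beyond $100h'$, so the construction continues.

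At the common point of these discs, $\alpha_j$ has palindromic prefixes $Z_{j,n}$ with $\log K(Z_{j,n})=h_{j,n}+O(1)$. The central letter of $Z_{j,n+2}$ is too large to occur in $Z_{j,n+1}$. Thus \eqref{ratio} and \eqref{nonper} hold.
\end{proof}

\section{Auxiliary results}

Besides Minkowski's second theorem, we use the following two results.

\begin{theoremA}[Schmidt \cite{Sch}]
Let $L_1,\ldots,L_d$ be linearly independent linear forms in $d$ variables with algebraic coefficients, and let $\delta>0$. The non-zero $x\in\Z^d$ with $|L_1(x)\cdots L_d(x)|\le|x|_\infty^{-\delta}$ lie in finitely many proper subspaces of $\Q^d$.
\end{theoremA}

\begin{theoremB}[Hoeffding \cite{Ho}]
A sum of $n$ independent random variables, each with values in an interval of length $\ell$, exceeds its mean by at least $n\gamma>0$ with probability at most $\exp(-2n\gamma^2/\ell^2)$.
\end{theoremB}

For $Z=a_1\ldots a_\ell$ put
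\[
M_Z=\begin{pmatrix}a_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_\ell&1\\1&0\end{pmatrix}=\begin{pmatrix}q&q'\\p&p'\end{pmatrix}.
\]
The first lemma is classical \cite{Pe}.

\begin{lemma}\label{basic}
The matrix $M_Z$ determines $Z$ and has determinant $\pm1$, and its transpose is $M_{\overline Z}$. We have $q=K(Z)$, $p/q=[0;Z]$ and $q'/q=[0;\overline Z]$. A continued fraction beginning with $Z$ is within $K(Z)^{-2}$ of $[0;Z]$. Finally, $K(Y)K(Z)\le K(YZ)\le2K(Y)K(Z)$.
\end{lemma}

To $\alpha$ we attach the matrix $G=\left(\begin{smallmatrix}1&0\\ \alpha&-1\end{smallmatrix}\right)$, which is its own inverse, and the linear forms $L_1,\ldots,L_4$ on the space of $2\times2$ matrices given by
\[
G\,y\,G^{\mathsf T}=\begin{pmatrix}L_1(y)&L_2(y)\\L_3(y)&L_4(y)\end{pmatrix}.
\]
Their determinant is $1$. These are the forms used in \cite{Bu}, and the point $x$ below comes from \cite{AB}. What we need in addition is a gap after the first minimum.

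\begin{lemma}\label{norm}
Let $(W,U,Z)$ be a reflection of $\alpha$ with denominator $Q=e^h$, and put $x=M_{Z\overline W}$. Then
\begin{equation}\label{prod}
|L_1(x)L_4(x)|\le4,\qquad|L_2(x)L_3(x)|\le K(U)^{-2}.
\end{equation}
If $\kappa(U)>36$, there are real numbers $w_1,\ldots,w_4$ with the following property. If $e^{\mu_1}\le\dots\le e^{\mu_4}$ are the successive minima of the lattice of integer matrices for the norm $\|y\|=\max_ae^{-w_a}|L_a(y)|$, then $\|x\|=e^{\mu_1}$ and
\[
\sum_aw_a=0,\qquad\sum_a\mu_a\le0,\qquad|w_a|,|\mu_a|\le\tfrac32h,\qquad\mu_2-\mu_1\ge\log\frac{\kappa(U)}{36}.
\]
\end{lemma}

\begin{proof}
For any prefix $Z=a_1\ldots a_\ell$, possibly empty, put $\beta_Z=q'/q$, $\tau_Z=[0;a_{\ell+1},\ldots]$ and $\Delta_Z=\operatorname{diag}(1/q,q)$. From $\alpha=(p+p'\tau_Z)/(q+q'\tau_Z)$ we get
\[
A_Z:=\Delta_ZGM_Z=\begin{pmatrix}1&\beta_Z\\-c_Z\tau_Z&c_Z\end{pmatrix},\qquad\tfrac12\le|c_Z|\le1.
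\]
Since $\det A_Z=\pm1$, the entries of $A_Z$ and of $A_Z^{-1}$ are at most $1$ in absolute value.

Write $y=M_ZBM_W^{\mathsf T}$. Then $y$ is integral if and only if $B=(b_{ij})$ is, and $y=x$ when $B$ is the identity. Put
\[
N=\Delta_ZGyG^{\mathsf T}\Delta_W=A_ZBA_W^{\mathsf T},\qquad
\|y\|_0=\max\{|N_{11}|,K(U)^2|N_{12}|,|N_{21}|,|N_{22}|\}.
\]
We have $|b_{ij}|\le4\|y\|_0$ and $N_{12}=c_Wf(\beta_Z,\tau_W)$, where
\[
f(\beta,\tau)=b_{12}+b_{22}\beta-b_{11}\tau-b_{21}\beta\tau.
\]
The expansions of $\beta_Z$ and $\tau_W$ both begin with $U$. So these two numbers and $r=[0;U]$ lie in an interval of length at most $K(U)^{-2}$.

For $y=x$ we get $1\le N_{11}\le2$, $|N_{12}|\le K(U)^{-2}$, $|N_{21}|\le1$ and $|N_{22}|\le2$. This proves \eqref{prod} and $1\le\|x\|_0\le2$.

Let $y$ be integral and not proportional to $x$. Then $B$ is not scalar, so $f(T,T)$ is a non-zero integer polynomial of degree at most $2$ and height at most $8\|y\|_0$. Both partial derivatives of $f$ are bounded by $8\|y\|_0$ on $[0,1]^2$. Hence $K(U)^2|f(r,r)|\le(2+16)\|y\|_0$, and therefore $\|y\|_0\ge\kappa(U)/18$.

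Write $\lambda_Y=\log K(Y)$ and take
\[
(w_a)=(\lambda_Z+\lambda_W,\ \lambda_Z-\lambda_W-2\lambda_U,\ \lambda_W-\lambda_Z,\ -\lambda_Z-\lambda_W)+\tfrac12\lambda_U(1,1,1,1),
\]
so that $\|y\|=K(U)^{-1/2}\|y\|_0$. The bound for $|w_a|$ follows from $\lambda_W+\lambda_U\le\lambda_Z$ and $\lambda_Z+\lambda_W\le h$. By the above, $x$ attains the first minimum, the gap is as stated, and $\mu_1\ge-h/2$. The unit ball has volume $16$, so Minkowski's second theorem gives $\sum\mu_a\le0$. Hence $\mu_4\le-3\mu_1\le3h/2$.
\end{proof}

\begin{lemma}\label{pal}
Let $(Z_n)$ be palindromic prefixes of $\alpha$, of increasing lengths, which satisfy \eqref{ratio} with $\theta>1$.
\begin{itemize}
\item[(a)] If they are all the palindromic prefixes of $\alpha$, then \eqref{nonper} holds.
\item[(b)] If \eqref{nonper} holds, then $\kappa(Z_{n+2})\ge K(Z_n)/5$ for large $n$. Moreover, $\alpha$ is not quadratic and $\theta\ge(1+\sqrt5)/2$.
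\end{itemize}
\end{lemma}

\begin{proof}
A prefix of a palindrome is also a suffix if and only if it is a palindrome. So we can write $Z_{n+1}=P_nZ_n$.

(a) Here $|P_n|$ is the least period of $Z_{n+1}$, and so it is non-decreasing in $n$. If it is a period of $Z_{n+2}$, then $P_{n+1}=P_n$. By Lemma \ref{basic}, $\log K(Z_{n+2})-2\log K(Z_{n+1})+\log K(Z_n)$ is then bounded. For large $n$ this contradicts \eqref{ratio}.

(b) Put $x_l=M_{Z_l}=\left(\begin{smallmatrix}q_l&p_l\\p_l&r_l\end{smallmatrix}\right)$. Suppose that $x_n,x_{n+1},x_{n+2}$ are linearly dependent. Multiplying on the right by $x_{n+1}^{-1}$, we see that $M_{P_{n+1}}$ is a combination of $M_{P_n}^{-1}$ and the identity. Thus $P_n$ and $P_{n+1}$ commute, and $Z_{n+2}=P_nP_{n+1}Z_n$. As $P_{n+1}Z_n$ is also a prefix of $Z_{n+2}$, this word has period $|P_n|$. So the three matrices are independent for large $n$.

Let $(a,b,c)$ attain $\kappa=\kappa(Z_{n+2})$ and put $R=aT^2+bT+c$. For $n\le l\le n+2$, Lemma \ref{basic} gives $|R(p_l/q_l)|\le4\kappa q_l^{-2}$. Since $q_lr_l-p_l^2=\pm1$, we obtain
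\[
|ar_l+bp_l+cq_l|\le5\kappa/q_l.
\]
One of these three integers is non-zero, so $\kappa\ge q_n/5$. If $\alpha$ were quadratic, its minimal polynomial would show that $\kappa(Z_n)$ is bounded.

Finally we argue as in \cite{DS}. The determinant of the three rows $(q_l,\,q_l\alpha-p_l,\,p_l\alpha-r_l)$ is a non-zero integer, and the last two entries of each row are at most $1/q_l$ in absolute value. Hence $q_nq_{n+1}\le6q_{n+2}$, and $1+\theta\le\theta^2$.
\end{proof}

The next two lemmas replace Roth's lemma. The first is a form of a classical property of fundamental forms \cite{GH}. The second is in the spirit of the product theorems of \cite{FW,Na}.

Let $S$ be a finite-dimensional space of polynomials on $\mathbb C^d$. For $y\in\mathbb C^d$, let $\operatorname{in}_yS$ be the span of the lowest homogeneous parts of the polynomials $z\mapsto P(y+z)$, where $P\in S\setminus\{0\}$. It is the graded space attached to the filtration of $S$ by order of vanishing at $y$, so $\dim\operatorname{in}_yS=\dim S$.

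\begin{lemma}\label{diff}
Let $Y\subset\mathbb C^d$ be an irreducible variety. For all $y$ in a dense Zariski open subset of $Y$, the space $\operatorname{in}_yS$ is stable under the derivative $\partial_v$ for every $v$ in the tangent space $T_yY$.
\end{lemma}

\begin{proof}
Let $S_r(y)$ be the space of $P\in S$ of order at least $r$ at $y$. Take the open set on which $Y$ is smooth and all the $\dim S_r(y)$ are minimal. There the $S_r(y)$ form holomorphic vector bundles.

Let $\Phi$ be the part of degree $r\ge1$ of $P(y+z)$, where $P\in S_r(y)$. Choose a holomorphic arc $y(\tau)$ in $Y$ with $y(0)=y$ and $y'(0)=v$, and a holomorphic family $P_\tau\in S_r(y(\tau))$ with $P_0=P$. The polynomial $P_\tau(y(\tau)+z)$ has no term of degree less than $r$. The same is true of its derivative at $\tau=0$, which is $\dot P(y+z)+\partial_vP(y+z)$ for some $\dot P\in S$. So $-\dot P$ lies in $S_{r-1}(y)$, and its part of degree $r-1$ is $\partial_v\Phi$.
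\end{proof}

\begin{lemma}\label{inv}
Let $\Phi\ne0$ be a polynomial in $m$ blocks of variables, of degree at most $E_s$ in the $s$-th block, and invariant under translation by a linear subspace $T$. For each $s$, let $\Xi_s$ be a set of variables of the $s$-th block whose restrictions to $T$ are linearly independent. Then $\Phi$ contains a monomial whose degree in $\Xi_s$ is at most $E_{s+1}+\dots+E_m$ for every $s$.
\end{lemma}

\begin{proof}
Write the variables as $(\xi,\zeta,z')$, where $\xi$ stands for $\Xi_1$ and $\zeta$ for the rest of the first block. There are linear maps $A,B$ with $(\xi,B\xi,A\xi)\in T$ for all $\xi$. Hence
\[
\Phi(\xi,\zeta,z')=\Psi(\xi,\zeta-B\xi,z'),\quad\text{where}\quad\Psi(\xi,\zeta,z')=\Phi(0,\zeta,z'-A\xi).
\]
The degree of $\Psi$ in $\xi$ is at most $E'=E_2+\dots+E_m$. Let $\Phi_0$ and $\Psi_0$ be the parts of highest degree in $(\xi,\zeta)$. They are related by the same substitution, so they have the same terms of lowest degree in $\xi$. Thus some monomial in $(\xi,\zeta)$, of degree at most $E'$ in $\xi$, has a non-zero coefficient $\Phi'(z')$ in $\Phi_0$.

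If $m=1$ we are done. Otherwise, compare the parts of highest degree in $(\xi,\zeta)$ in the identity $\Phi(z+v)=\Phi(z)$, for $v\in T$. This shows that $\Phi'$ is invariant under the projection of $T$ to the last $m-1$ blocks, and we conclude by induction.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $t$ be the transcendence degree of $\Q(\alpha_1,\ldots,\alpha_k)$.

\medskip\noindent\textbf{The case $\rho\eps=0$.}
We must show that $t>0$. Suppose that $\alpha=\alpha_1$ is algebraic, and take reflections with $Q\to\infty$ and $K(U)\ge Q^\delta$. The word $Z\overline W$ and its reversal both begin with $WU$. So the matrices $x$ of Lemma \ref{norm}, whose largest entry is $Q$, satisfy
\[
x/Q\longrightarrow\begin{pmatrix}1&\alpha\\ \alpha&\alpha^2\end{pmatrix}.
\]
By \eqref{prod} and Theorem A, infinitely many of them lie in one rational hyperplane. It contains the limit, and $1,\alpha,\alpha^2$ are linearly independent over $\Q$, so it is the space of symmetric matrices. On that space $L_2=L_3$, the forms $L_1,L_2,L_4$ are independent, and \eqref{prod} gives $|L_1L_2L_4(x)|\le4Q^{-\delta}$. Theorem A now puts the limit in a rational plane, a contradiction.

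\medskip\noindent\textbf{The case $\rho\eps>0$.}
We use auxiliary polynomials in many approximations, with weights controlled by the law of large numbers as in \cite{FW}. The scales will have bounded ratios, as in Schneider's precursor of Roth's theorem \cite{Schn}. This keeps the degrees fixed. The cost of the transcendental coefficients is then exponential in $t$ at each scale, while the gain is exponential in $k$.

\smallskip\noindent\emph{Step 1: the scales.}
The polynomials of degree at most $E\ge1$ in $\alpha_1,\ldots,\alpha_k$, with rational coefficients, form a $\Q$-space of dimension at most $c_0E^t$, with $c_0$ independent of $E$. Indeed, this dimension is the Hilbert function of an affine variety of dimension $t$. For a positive integer $m$, put
\[
\omega=\log(21C),\qquad\eta=\frac{\eps}{21},\qquad n=km,\qquad\Lambda=\frac{m\omega}{0.995\,\rho}.
\]
Suppose that the theorem fails. Then $t\Lambda\le\eps^2n/7960$, whereas $\eta^2n/18=\eps^2n/7938$. So we can fix $m$ such that
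\begin{equation}\label{m}
c_0(4nCe^\Lambda)^te^{-\eta^2n/18}+e^{-\eta^2n/18}+e^{-n/800}<1.
\end{equation}

Enumerate the non-zero elements $F_1,F_2,\ldots$ of $\Z[T_1,\ldots,T_k]$. For every $\nu$, the set $\mathcal G_{F_1\cdots F_\nu}$ meets some interval of length $\Lambda$ beyond $\nu$ in a set of measure greater than $m\omega$. This set contains points $u_1<\dots<u_m$ which are congruent modulo $\omega$. Put $X=e^{u_1}$.

For each $u_s$ choose $k$ reflections satisfying (i)--(iii). We index these $n$ reflections by the pairs $i=(s,j)$. For large $\nu$, Lemma \ref{norm} provides matrices $x_i$ and numbers $h_i$, $w_{i,a}$, $\mu_{i,a}$, all depending on $\nu$. The forms $L_{i,a}$, attached to $\alpha_j$, do not depend on $\nu$. After passing to a subsequence, $h_i/X$, $w_{i,a}/X$ and $\mu_{i,a}/X$ tend to limits $\bar h_i$, $\bar w_{i,a}$ and $\bar\mu_{i,a}$. By (i), (ii) and Lemma \ref{norm},
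\begin{gather}
1\le\bar h_i\le Ce^\Lambda,\qquad\bar h_{(s',j')}\ge21^{s'-s}\,\bar h_{(s,j)}\quad(s'>s),\label{sep}\\
\sum_a\bar w_{i,a}=0,\quad\sum_a\bar\mu_{i,a}\le0,\quad|\bar w_{i,a}|,|\bar\mu_{i,a}|\le\tfrac32\bar h_i,\quad\bar\mu_{i,a}-\bar\mu_{i,1}\ge\eps\bar h_i\ \ (a\ge2).\label{lim}
\end{gather}

\smallskip\noindent\emph{Step 2: a large space of auxiliary polynomials.}
Put $D=\max_i\bar h_i$ and $D_i=\lceil D/\bar h_i\rceil$, so that
\[
D\le D_i\bar h_i\le2D,\qquad\sum_iD_i\le2nCe^\Lambda.
\]
Let $\mathcal E$ be the set of arrays $\e=(e_{i,a})$ of non-negative integers with $\sum_{a=1}^4e_{i,a}=D_i$ for all $i$. For the uniform measure on $\mathcal E$, the $n$ rows are independent and $e_{i,a}$ has mean $D_i/4$. Write $\bar w\cdot\e=\sum\bar w_{i,a}e_{i,a}$, and define $\bar\mu\cdot\e$ likewise. By \eqref{lim}, both sums have mean at most $0$, and each row contributes a term in $[-3D,3D]$. Theorem B gives
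\begin{equation}\label{tails}
\Pr(\bar w\cdot\e>\eta nD)\le e^{-\eta^2n/18},\qquad\Pr(\bar\mu\cdot\e>\eta nD)\le e^{-\eta^2n/18}.
\end{equation}

Consider the rational polynomials $P$ in $n$ matrices $y_i$ which are homogeneous of degree $D_i$ in $y_i$. They form a space of dimension $|\mathcal E|$. Each has a unique expansion
\[
P=\sum_{\e\in\mathcal E}p_{\e}\prod_{i,a}L_{i,a}(y_i)^{e_{i,a}}.
\]
Since $G^{-1}=G$, the coefficient $p_{\e}$ is a rational polynomial of degree at most $2\sum D_i$ in $\alpha_1,\ldots,\alpha_k$. The equation $p_{\e}=0$ therefore amounts to at most $c_0(4nCe^\Lambda)^t$ rational linear conditions on $P$. Impose it whenever $\bar w\cdot\e>\eta nD$, and let $S$ be the complex span of the solutions. This space does not depend on $\nu$, and
\begin{equation}\label{dim}
\dim S\ge\bigl(1-c_0(4nCe^\Lambda)^te^{-\eta^2n/18}\bigr)|\mathcal E|.
\end{equation}

\smallskip\noindent\emph{Step 3: vanishing.}
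Let $b_{i,1}=x_i,b_{i,2},b_{i,3},b_{i,4}$ be independent integer matrices attaining the successive minima. For $P\in S$ write
\[
P\Bigl(\bigl(\textstyle\sum_az_{i,a}b_{i,a}\bigr)_i\Bigr)=\sum_{\e\in\mathcal E}c_{\e}(P)\prod_{i,a}z_{i,a}^{e_{i,a}}.
\]
Let $P$ belong to a fixed basis of $S$ with integer coefficients, so that the $c_{\e}(P)$ are integers. On the polydisc $|z_{i,a}|\le e^{-\mu_{i,a}}$ we have $|L_{i,a}|\le4e^{w_{i,a}}$, and hence $|P|\le\exp((\eta nD+o(1))X)$ as $\nu\to\infty$. Cauchy's inequalities give
\[
|c_{\e}(P)|\le\exp\bigl((\eta nD+\bar\mu\cdot\e+o(1))X\bigr).
\]
Consequently, for large $\nu$ and all $P\in S$,
\begin{equation}\label{van}
c_{\e}(P)=0\quad\text{whenever}\quad\bar\mu\cdot\e<-\eta nD.
\end{equation}

\smallskip\noindent\emph{Step 4: tangent directions.}
Consider the points $x=(x_i)\in\mathbb C^{4n}$. Pass to an infinite subsequence whose Zariski closure $Y$ is minimal. Then $Y$ is irreducible, and every dense open subset of $Y$ contains $x$ for all large $\nu$.

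Fix $s$. The upper left entries of $x_{(s,1)},\ldots,x_{(s,k)}$ are the denominators of the reflections. By (iii), a given non-zero integer polynomial does not vanish at them for large $\nu$. The same holds for a complex polynomial, as one sees by expanding its coefficients in a basis over $\Q$. So these $k$ coordinates are algebraically independent on $Y$, and their differentials are independent on a dense open subset.

Now fix a large $\nu$ such that \eqref{van} holds and $x$ lies in these $m$ open sets and in that of Lemma \ref{diff}. Put $T=T_xY$, and use the $z_{i,a}$ as linear coordinates on $\mathbb C^{4n}$. For each $s$, the coordinates $z_{(s,j),a}$ have rank at least $k$ on $T$. The function $\det y_i$ is constant on $Y$, and its differential at $x_i$ takes the value $\pm2$ on $b_{i,1}=x_i$. So, on $T$, the coordinate $z_{i,1}$ is a combination of $z_{i,2},z_{i,3},z_{i,4}$. We can therefore choose a set $\Xi_s$ of $k$ coordinates $z_{(s,j),a}$, all with $a\ge2$, which are independent on $T$. Let $\Xi$ be the set of the $n$ pairs $(i,a)$ so chosen, and put
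\[
g(\e)=\sum_{(i,a)\in\Xi}\bar h_ie_{i,a}.
\]
The mean of $g$ is at least $nD/4$, and each row contributes a term in $[0,2D]$. By Theorem B,
\begin{equation}\label{g}
\Pr\bigl(g(\e)<nD/5\bigr)\le e^{-n/800}.
\end{equation}

\smallskip\noindent\emph{Step 5: the contradiction.}
Put $z^{\e}=\prod_i\prod_{a\ge2}z_{i,a}^{e_{i,a}}$. These $|\mathcal E|$ monomials are distinct, and
\[
P(x+z)=\sum_{\e}c_{\e}(P)\,z^{\e}\prod_i(1+z_{i,1})^{e_{i,1}}.
\]
By \eqref{van}, we get
\begin{equation}\label{supp}
\operatorname{in}_xS\subset\operatorname{span}\{z^{\e}:\ \bar\mu\cdot\e\ge-\eta nD\}.
\end{equation}

Call $\e$ \emph{typical} if $\bar\mu\cdot\e\le\eta nD$ and $g(\e)\ge nD/5$. By \eqref{m}, \eqref{tails}, \eqref{dim} and \eqref{g}, the dimension of $\operatorname{in}_xS$ exceeds the number of non-typical arrays. Hence $\operatorname{in}_xS$ contains a non-zero combination of typical monomials. Differentiate it in directions of $T$ for as long as this can be done without obtaining zero. The result $\Phi\ne0$ is invariant under translation by $T$, and it lies in $\operatorname{in}_xS$ by Lemma \ref{diff}.

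Apply Lemma \ref{inv} with $E_s=\sum_jD_{(s,j)}$, and let $z^{\e'}$ be the monomial of $\Phi$ which it provides. By \eqref{sep},
\[
g(\e')\le\sum_s\Bigl(\max_j\bar h_{(s,j)}\Bigr)\sum_{s'>s}E_{s'}\le\sum_s\sum_{s'>s}2kD\cdot21^{s-s'}\le\frac{nD}{10}.
\]
By construction, $z^{\e'}$ divides a typical monomial $z^{\e}$. The rows of $\e$ and $\e'$ have the same sums, so \eqref{lim} gives
\[
\bar\mu\cdot\e-\bar\mu\cdot\e'=\sum_i\sum_{a\ge2}(\bar\mu_{i,a}-\bar\mu_{i,1})(e_{i,a}-e'_{i,a})\ge\eps\bigl(g(\e)-g(\e')\bigr)\ge\frac{\eps nD}{10}>2\eta nD.
\]
Thus $\bar\mu\cdot\e'<-\eta nD$, which contradicts \eqref{supp}. \qed

\section{Proofs of Theorems \ref{T1} and \ref{T3}}

Let $\alpha_1,\ldots,\alpha_k$ have palindromic ratios $\theta_1,\ldots,\theta_k\le\Theta$, and fix corresponding sequences of palindromes. For $u\ge0$, let $Z_j(u)$ be the first term of the $j$-th sequence with $\log K(Z_j(u))\ge e^u$. Put
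\[
Q_j(u)=K(Z_j(u)),\qquad\phi_j(u)=\log\log Q_j(u)-u,
\]
so that $0\le\phi_j(u)\le\log\theta_j+o(1)$. By Lemma \ref{pal}, the $\alpha_j$ are not quadratic, and for large $u$ these palindromes satisfy (i) and (ii) with $\delta=1$, any $C>\Theta$ and any $\eps<\Theta^{-2}$. It remains to study (iii).

View $\phi(u)=(\phi_j(u))_j$ in the torus $\mathbb T=\prod_j\R/(\log\theta_j)\Z$. Let $\sigma$ be a weak limit of the distributions of $\phi(u)$ for $0\le u\le A$, along a sequence $A\to\infty$. By \eqref{ratio}, for each fixed $v$,
\[
\phi(u+v)-\phi(u)+(v,\ldots,v)\longrightarrow0\quad\text{in }\mathbb T.
\]
So $\sigma$ is invariant under the closure $H$ of the diagonal, which is a subtorus.

Let $f_j:\mathbb T\to[1,\theta_j)$ be the exponential of the $j$-th coordinate, taken in $[0,\log\theta_j)$. These functions are continuous outside the closed set $\mathcal B$ where some coordinate vanishes, and $\sigma(\mathcal B)=0$ by invariance. For $c\in\R^k\setminus\{0\}$ let $\mathcal D_c$ be the zero set of $\sum c_jf_j$. Let $\mathcal D$ be the union of the $\mathcal D_c$ over $c\in\Z^k\setminus\{0\}$.

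Fix $F\ne0$. If $F(Q_1(u),\ldots,Q_k(u))=0$, then the two largest terms of this sum are comparable. Hence $\sum c_j\log Q_j(u)=O(1)$ for some $c$ in a finite subset of $\Z^k\setminus\{0\}$ depending on $F$, and so
\begin{equation}\label{rel}
\sum_jc_je^{\phi_j(u)}=o(1).
\end{equation}
As $u\to\infty$ through such values, $\phi(u)$ approaches the union of $\mathcal B$ and of these finitely many $\mathcal D_c$, which is a closed set. By weak convergence, their proportion in $[0,A]$ is at most $\sigma(\mathcal D)+o(1)$ along our sequence. So Condition $(*)_{\eps,C,\rho}$ holds with $\rho=1-\sigma(\mathcal D)$. If the $\alpha_j$ lie in $\mathbb L$, Theorem \ref{T2} gives
\begin{equation}\label{final}
(1-\sigma(\mathcal D))\,k\le8000\,t\,\Theta^4\log(21\Theta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose first that the $\theta_j$ are pairwise multiplicatively independent. By Kronecker's theorem, $H$ projects onto the product of any two factors of $\mathbb T$. So the coordinates induce distinct non-zero linear forms $\ell_j$ on the Lie algebra of $H$. On a coset of $H$, near a point $\phi\notin\mathcal B$, the function $\sum c_jf_j$ takes the form $v\mapsto\sum c_jf_j(\phi)e^{\ell_j(v)}$. This is analytic and not identically zero, because distinct exponentials are linearly independent. Thus $\mathcal D_c$, like $\mathcal B$, meets each coset in a set of Haar measure zero. Since $\sigma$ is $H$-invariant, Fubini's theorem gives
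\begin{equation}\label{null}
\sigma(\mathcal D_c)=0\qquad\text{for every }c\in\R^k\setminus\{0\}.
\end{equation}
The second assertion now follows from \eqref{final}.

Suppose next that infinitely many ratios are at most $\Theta$. By what has just been proved, there is an infinite set $\mathcal R$ of them whose logarithms are commensurable. Given $k$, we choose $\theta_1,\ldots,\theta_k\in\mathcal R$ successively so that, for $2\le r\le k$, the set
\[
\mathcal A_r=\{f_r\in\Q f_1+\dots+\Q f_{r-1}\}
\]
has mass at most $1/(2k)$ for every probability measure invariant under the diagonal. Since $\mathcal D=\bigcup\mathcal A_r$, this gives $\sigma(\mathcal D)\le1/2$, which contradicts \eqref{final} for large $k$.

Let $\Pi>0$ be a common multiple of $\log\theta_1,\ldots,\log\theta_{r-1}$. For a candidate $\theta_r\in\mathcal R$, write $(\log\theta_r)/\Pi=N/N'$ in lowest terms. Put $\zeta=e^{\Pi/N'}=\theta_r^{1/N}$, and let $d$ be the degree of $\zeta$ over $\Q(e^\Pi)$. By Lemma \ref{pal}, $\mathcal R$ lies in a compact subset of $(1,\infty)$, so $N$ and $N'$ tend to infinity as $\theta_r$ runs through $\mathcal R$. So does $d$: it equals $N'$ if $e^\Pi$ is transcendental, and otherwise Northcott's theorem applies, since the numbers $\zeta$ have bounded Weil height.

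The conjugates of $\zeta$ over the real field $\Q(e^\Pi)$ all have modulus $\zeta$, so its norm is $\pm\zeta^d$. Hence $\zeta^d\in\Q(e^\Pi)$, and powers of $\zeta$ with exponents distinct modulo $d$ are linearly independent over $\Q$.

Translation by $(\Pi,\ldots,\Pi)$ fixes $f_1,\ldots,f_{r-1}$. Over $N$ successive translations, $f_r$ takes the values $c\zeta^l$, $0\le l<N$, for some $c>0$. The exponents $l$ for which $c\zeta^l\in\Q f_1+\dots+\Q f_{r-1}$ lie in at most $r-1$ classes modulo $d$. So the mass of $\mathcal A_r$ is at most $(r-1)(1/d+1/N)$, which is less than $1/(2k)$ for a suitable $\theta_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose transcendental, pairwise multiplicatively independent numbers $\theta_1,\ldots,\theta_r$ in $(2,3)$, and repeat each $\xi_{\theta_j}$ exactly $l$ times. For its $l$ copies use $Z_j(u)$ and the next $l-1$ palindromes of the same sequence. For large $u$, (i) and (ii) hold with $C=3^l$, $\delta=1$ and $\eps=1/9$.

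If a fixed non-zero polynomial vanishes at the $rl$ denominators, we obtain \eqref{rel} with $c_j=R_j(\theta_j)$. Here the $R_j$ are integer polynomials from a finite set, not all zero. As the $\theta_j$ are transcendental, $c\ne0$. By \eqref{null} and the argument following \eqref{rel}, condition (iii) holds on a set of upper density $1$.
\end{proof}

\end{document}
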